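\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\unit}{\mathbf 1}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbV}{\mathbb V}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dual}{\mathrm d}
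\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\title{The Berkovich spectrum of a tensor-triangulated category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to a rigid tensor-triangulated category a compact Hausdorff space of real valuations on its objects. This space contains the points of the Balmer spectrum, supplies a generic fibre for the formal spectrum of Heard and Nielsen, and computes the asymptotic number of extensions needed to build one object from another. For finite $p$-local spectra we prove that its points are the formal groups over real valuation rings, up to isomorphism and extension of scalars. This extends the thick subcategory theorem from fields to valuation rings. We deduce that the $K(n)$-local and $T(n)$-local categories have the same generic fibre, namely analytic Lubin--Tate space modulo the Morava stabilizer group.
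\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Balmer spectrum \cite{Bal05} records where the objects of a tensor-triangulated category vanish. For finite $p$-local spectra its points are the chromatic heights, by the thick subcategory theorem of Hopkins and Smith \cite{HS98}. Since heights classify formal groups over algebraically closed fields, the category of finite spectra knows the field-valued points of the moduli stack of formal groups. Most of the geometry of that stack, however, lies in the way formal groups deform, and the Balmer spectrum does not record this.

The loss is clearest at a single height. Heard and Nielsen \cite{HN26} define a formal spectrum $\Spf(\cK,Y)$ for a tt-category completed along a Thomason subset, and show that for the $K(n)$-local category it has one point. The Balmer spectrum of the dualizable $K(n)$-local spectra has $n+1$ points; this is the Hovey--Strickland conjecture, which was reduced to a question of Chai in \cite{BHN22} and recently settled in \cite{OAI26,Ma26}. Lubin--Tate space also has one point as a formal scheme, but its generic fibre is an analytic space of dimension $n-1$. It is natural to ask whether the tt-category sees this generic fibre.

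We show that it does. Let $\cK$ be a \emph{$2$-ring}, that is, a small idempotent-complete stably symmetric monoidal $\infty$-category in which every object is dualizable. For $X\in\cK$ let $\xi_X\colon A_X\to\unit$ be the fibre of the coevaluation $\unit\to X\otimes X^\vee$, and put
\[
X*Y=\cone(\xi_X\otimes\xi_Y),\qquad X^{*k}=\cone(\xi_X^{\otimes k}).
\]
The map $\xi_X$ plays the role of the annihilator of $X$, and $*$ multiplies annihilators. A \emph{valuation} on $\cK$ is a function $\nu$ from isomorphism classes of objects to $[0,\infty]$ with $\nu(0)=0$, $\nu(\unit)=\infty$ and
\begin{equation}\label{eq:axioms}
\begin{gathered}
\nu(X\oplus Y)=\max(\nu X,\nu Y),\qquad \nu(X\otimes Y)=\min(\nu X,\nu Y),\\
\nu(X*Y)=\nu X+\nu Y .
\end{gathered}
\end{equation}
The valuations form a compact Hausdorff space $\cM(\cK)$, which we call the \emph{Berkovich spectrum}. It depends only on the homotopy tt-category of $\cK$. The valuations with values in $\{0,\infty\}$ are the Balmer primes.

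Balmer's theorem says when $X$ can be built from tensor multiples of $Y$. Our first result says how many steps this takes, asymptotically. Let $\level_Y(X)$ be the least $m$ such that $X$ is a retract of an object with a filtration by $m$ layers of the form $Y\otimes N$.

\begin{ThmAlpha}[Theorem \ref{thm:level}]\label{thm:A}
For all objects $X,Y$ of a $2$-ring $\cK$,
\[
\lim_{k\to\infty}\frac{\level_Y(X^{*k})}{k}
=\sup\Bigl\{\frac{\nu(X)}{\nu(Y)} \Bigm| \nu\in\cM(\cK),\ \nu(X)>0,\ \nu(Y)<\infty\Bigr\},
\]
and the supremum is attained if it is nonzero.
\end{ThmAlpha}

Our main result computes the Berkovich spectrum of the category $\Sp^c_{(p)}$ of finite $p$-local spectra. Consider pairs $(C,F)$, where $C$ is a field with a possibly trivial valuation $C\to\mathbb R\cup\{\infty\}$, its valuation ring $\cO_C$ is a $\bbZ_{(p)}$-algebra, and $F$ is a one-dimensional commutative formal group over $\cO_C$. Call two pairs equivalent if the formal groups become isomorphic over the valuation ring of a common isometric extension. The equivalence classes form a quotient $\cM_{\mathrm{fg}}^{\mathrm{an}}$ of the Berkovich space of the Lazard ring.

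\begin{ThmAlpha}[Theorem \ref{thm:sphere}]\label{thm:B}
For every prime $p$ there is a homeomorphism
\[
\cM_{\mathrm{fg}}^{\mathrm{an}}\xrightarrow{\ \sim\ }\cM(\Sp^c_{(p)}).
\]
For finite $p$-local spectra the limit in Theorem \ref{thm:A} is rational or infinite. If it is neither $0$ nor $\infty$, it is attained at a formal group over a discrete valuation ring.
\end{ThmAlpha}

The valuation attached to $F$ measures the torsion exponent of a homology theory with formal group $F$. The theorem says that there are no other valuations, and that finite spectra separate inequivalent formal groups. It includes formal groups whose special fibre has infinite height.

For $Z\in\cK$, the valuations with $0<\nu(Z)<\infty$, taken up to scaling, form the \emph{generic fibre} of $\Spf(\cK,\supp Z)$. Like the formal spectrum, it is unchanged by completion (Theorem \ref{thm:completion}). For ordinary rings it is the usual Berkovich generic fibre (Proposition \ref{prop:rings}). To state the chromatic case, let $E_n$ be Morava $E$-theory, $\mathfrak m\subset\pi_0E_n$ the maximal ideal and $\bbG_n$ the extended Morava stabilizer group. Let $\cX_n$ be the space of nonnegative real valuations on $\pi_0E_n$ whose minimum on $\mathfrak m$ is $1$. This is the open Lubin--Tate ball of dimension $n-1$, compactified by its boundary in characteristic $p$.

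\begin{ThmAlpha}[Theorems \ref{thm:telescope} and \ref{thm:LT}]\label{thm:C}
Let $p$ be a prime and $n\geq1$. The functor $L_n\colon (L_n^f\Sp)^c\to(L_n\Sp)^c$ induces a homeomorphism of Berkovich spectra. The formal spectra of the dualizable $K(n)$-local and $T(n)$-local spectra have generic fibres
\[
\Spf(\Sp_{K(n)}^\dual)_\eta\ \cong\ \Spf(\Sp_{T(n)}^\dual)_\eta\ \cong\ \cX_n/\bbG_n .
\]
\end{ThmAlpha}

Thus the telescope conjecture, which is false for $n\geq2$ \cite{BHLS23}, holds on generic fibres.

\medskip
Several ideas used below come from earlier work. Theorem \ref{thm:A} is modelled on the theorems of Samuel and Rees on powers of ideals in a noetherian ring \cite{Sam52,Ree56}, and has the same form as Strassen's duality for asymptotic spectra \cite{Str88}. Spaces of real valuations on rings are due to Berkovich \cite{Ber90}, and invariant valuations go back to Luna and Vust \cite{LV83}. Levels are studied in \cite{Chr98,ABIM10,Mat17}, and maps that annihilate their own cone appear as ``ideals'' in \cite[\S8]{Sti03}. Proposition \ref{prop:generic} is an analogue of the genericity of vanishing lines \cite{HPS99}. Our main topological input is the nilpotence theorem \cite{DHS88}, in the form of the sublinear vanishing curve of Hopkins and Smith. Burklund \cite{Bur22} used that curve to bound torsion exponents in the stable stems. His valuations on stable categories are additive on direct sums, and so differ from ours. We do not use the Hovey--Strickland conjecture. We treat generic fibres as topological spaces and do not construct structure sheaves on them.

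\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:val} sets up valuations, and Section \ref{sec:level} proves Theorem \ref{thm:A}. Section \ref{sec:generic} treats localization, completion and generic fibres. In Section \ref{sec:even} we compute the Berkovich spectrum of certain even ring spectra, including periodic complex bordism. Section \ref{sec:chromatic} descends to the sphere and proves Theorems \ref{thm:B} and \ref{thm:C}. Section \ref{sec:examples} contains examples.

\section{Valuations on a tt-category}\label{sec:val}

Fix a $2$-ring $\cK$. For maps $a\colon A\to\unit$ and $b\colon B\to\unit$ in $\cK$ we write $ab$ for $a\otimes b$. We say that $a$ \emph{kills} $M\in\Ind(\cK)$ if $a\otimes M$ is null.

\begin{Lem}\label{lem:kill}
Let $a\colon A\to\unit$ and $b\colon B\to \unit$ be maps in $\cK$.
\begin{enumerate}
\item[(a)] The objects killed by $a$ are closed under retracts, sums and tensoring with arbitrary objects. If $a$ kills $X\in\cK$, then it kills $X^\vee$.
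\item[(b)] The map $a$ kills $M$ if and only if $M\to\cone(a)\otimes M$ is split injective. In that case $u\circ a=0$ for every $u\colon\unit\to M$.
\item[(c)] If $M'\to M\to M''$ is a cofibre sequence, $a$ kills $M'$ and $b$ kills $M''$, then $ab$ kills $M$.
\item[(d)] Let $X\in\cK$ and let $Q$ be an associative algebra in $\Ind(\cK)$. Then $a$ kills $X\otimes Q$ if and only if $A\to\unit\to X\otimes X^\vee\otimes Q$ is null. In particular, $a$ kills $X$ if and only if $a$ factors through $\xi_X$.
\end{enumerate}
\end{Lem}

\begin{proof}
Parts (a) and (b) are immediate, using that $X^\vee$ is a retract of $X^\vee\otimes X\otimes X^\vee$. In (c), the map $b\otimes M$ lifts to $M'$, so $ab\otimes M$ factors through $a\otimes M'$. In (d), one direction follows from (a) and (b). For the other, the given map is adjoint to a map $A\otimes X\to X\otimes Q$, whose $Q$-linear extension is $a\otimes X\otimes Q$.
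\end{proof}

\begin{Rem}\label{rem:ideals}
Call $a$ an \emph{ideal} if it kills $\cone(a)$. By (b) and (d), an ideal $a$ and the map $\xi_{\cone(a)}$ factor through one another, so they kill the same objects. Each $\xi_X$ is an ideal. A product of ideals is an ideal by (c), because of the cofibre sequence
\begin{equation}\label{eq:oct}
\cone(a)\otimes B\to\cone(ab)\to\cone(b).
\end{equation}
Hence $\xi_{X*Y}$ kills the same objects as $\xi_X\xi_Y$, and $\xi_{X^{*k}}$ kills the same objects as $\xi_X^k$.
\end{Rem}

\begin{Def}
For $X,Y\in\cK$ and $M\in\Ind(\cK)$, write $X\preceq_MY$ if $\xi_Y$ kills $X\otimes M$. Equivalently, $X\otimes M$ is a retract of a tensor multiple of $Y$. Write $X\sim_MY$ if $X\preceq_MY$ and $Y\preceq_MX$. We omit $M$ when $M=\unit$.
\end{Def}

\begin{Lem}\label{lem:order}
The relation $\preceq_M$ is a preorder, and it implies $\preceq_{M\otimes N}$ for every $N$. For this preorder, $0$ is least, $\unit$ is greatest, $X\oplus Y$ is a supremum and $X\otimes Y$ is an infimum of $X$ and $Y$. The operation $*$ is monotone. Up to $\sim$ it is commutative and associative with unit $0$, and $X^{*k}$ is the $k$-th power of $X$.
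\end{Lem}

\begin{proof}
If $X\preceq_MY$, then $X\otimes M$ is a retract of $Y\otimes Y^\vee\otimes X\otimes M$. This gives transitivity and the statement about infima. The statement about suprema follows from Lemma \ref{lem:kill}(a). Monotonicity of $*$ follows by tensoring \eqref{eq:oct} with $M$ and applying Lemma \ref{lem:kill}(c). The last sentence follows from Remark \ref{rem:ideals}.
\end{proof}

\begin{Def}
The \emph{Berkovich spectrum} $\cM(\cK)$ is the set of valuations \eqref{eq:axioms} on $\cK$, with the topology of pointwise convergence.
\end{Def}

\begin{Rem}
The space $\cM(\cK)$ is closed in a product of copies of $[0,\infty]$, so it is compact Hausdorff. It is contravariant in $\cK$, and $\mathbb R_{>0}$ acts on it by scaling. If $X\preceq Y$, then $X$ is a summand of $Y\otimes Y^\vee\otimes X$, so $\nu(X)\leq\nu(Y)$. By Lemma \ref{lem:kill}(c), it follows that $\nu(X)\leq\nu(X')+\nu(X'')$ for every cofibre sequence $X'\to X\to X''$. Therefore $\{\nu=0\}$ and $\{\nu<\infty\}$ are Balmer primes, the \emph{special} and \emph{generic} points of $\nu$. Conversely, every prime $\mathcal P$ defines a valuation, equal to $0$ on $\mathcal P$ and to $\infty$ elsewhere.
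\end{Rem}

\section{The asymptotic level}\label{sec:level}

By Lemma \ref{lem:kill} and \eqref{eq:oct}, we have $\level_Y(X)\leq m$ if and only if $\xi_Y^m$ kills $X$, that is, $X\preceq Y^{*m}$.

\begin{Def}
For $X,Y\in\cK$ and $M\in\Ind(\cK)$ set
\[
\lambda(X,Y;M)=\inf\{\,m/k\mid k\geq1,\ m\geq0,\ X^{*k}\preceq_MY^{*m}\,\}\in[0,\infty].
\]
The \emph{asymptotic level} is $\lambda(X,Y)=\lambda(X,Y;\unit)$.
\end{Def}

By Lemma \ref{lem:order} the function $k\mapsto\level_Y(X^{*k})$ is nondecreasing and subadditive. So $\lambda(X,Y)$ is the limit in Theorem \ref{thm:A}.

\begin{Lem}\label{lem:filtration}
Suppose that $M$ has a filtration with $s$ layers, and that $a$ kills $X\otimes G$ for each layer $G$. Then $a^{j+s-1}$ kills $X^{*j}\otimes M$ for all $j\geq1$.
\end{Lem}

\begin{proof}
By \eqref{eq:oct}, the object $X^{*j}$ has a filtration with $j$ layers, each a tensor multiple of $X$. The tensor product filtration on $X^{*j}\otimes M$ has $j+s-1$ layers. Each of them is a direct sum of tensor products of layers, and so is killed by $a$.
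\end{proof}

\begin{Prop}\label{prop:generic}
For $X,Y\in\cK$ and $r\geq0$, the objects $M$ with $\lambda(X,Y;M)\leq r$ form a thick tensor ideal of $\Ind(\cK)$.
\end{Prop}

\begin{proof}
Only closure under extensions needs an argument. Let $M'\to M\to M''$ be a cofibre sequence with outer terms in the class, and let $r'>r$. Passing to a common denominator, we find $m/k\leq r'$ such that $\xi_Y^m$ kills both $X^{*k}\otimes M'$ and $X^{*k}\otimes M''$. By Lemma \ref{lem:filtration}, the map $\xi_Y^{m(j+1)}$ kills $X^{*kj}\otimes M$. Letting $j\to\infty$ gives $\lambda(X,Y;M)\leq r'$.
\end{proof}

In a commutative ring, two elements become comparable for divisibility on the charts of a blow-up. The next result provides a substitute for these charts in any $2$-ring.

\begin{Prop}\label{prop:dichotomy}
Let $a\colon A\to\unit$ and $b\colon B\to\unit$ be ideals with cones $X$ and $Y$. There is a cofibre sequence $\unit\to D_+\oplus D_-\to D_0$ in $\Ind(\cK)$ such that
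\[
X\preceq_{D_+}Y,\qquad X\preceq_{D_0}Y,\qquad Y\preceq_{D_-}X .
\]
\end{Prop}

\begin{proof}
For $n\geq0$ put
\[
N_n=(B\otimes A^\vee)^{\otimes n},\quad N_{-n}=(A\otimes B^\vee)^{\otimes n},\quad H_n=B\otimes N_n,\quad H_{-n-1}=A\otimes N_{-n}.
\]
These objects form a zigzag, infinite in both directions:
\[
\cdots\xrightarrow{\,a\,}N_{-1}\xleftarrow{\,b^\vee}H_{-1}\xrightarrow{\,a\,}N_0\xleftarrow{\,b\,}H_0\xrightarrow{\,a^\vee}N_1\xleftarrow{\,b\,}\cdots .
\]
Each leftward map $l_n\colon H_n\to N_n$ is a tensor multiple of $b$ or $b^\vee$. Each rightward map $r_n\colon H_n\to N_{n+1}$ is a tensor multiple of $a$ or $a^\vee$. Let $D_+$, $D_-$ and $D_0$ be the cones of the maps $l-r$ on
\[
\bigoplus_{n\geq0}H_n\to\bigoplus_{n\geq0}N_n,\qquad
\bigoplus_{n<0}H_n\to\bigoplus_{n\leq0}N_n,\qquad
\bigoplus_{n\in\bbZ}H_n\to\bigoplus_{n\in\bbZ}N_n .
\]
Then $D_0$ is the pushout of $D_+\leftarrow N_0\to D_-$ and $N_0=\unit$, which gives the cofibre sequence.

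Since $a$ kills $X$ and $X^\vee$, every $r_n\otimes X$ is null. So $D_+\otimes X$ and $D_0\otimes X$ are sums of objects $\cone(l_n)\otimes X$. These are tensor multiples of $Y$ or $Y^\vee$, and hence are killed by $\xi_Y$. In the same way $D_-\otimes Y$ is the sum of the objects $\cone(r_n)\otimes Y$ for $n<0$, and is killed by $\xi_X$.
\end{proof}

In what follows, $\sup\varnothing=0$ and $t/0=\infty$ for $t>0$.

\begin{Thm}\label{thm:level}
For $X_0,Y_0\in\cK$, the number $\lambda(X_0,Y_0)$ is the supremum of $\nu(X_0)/\nu(Y_0)$ over all $\nu\in\cM(\cK)$ with $\nu(X_0)>0$ and $\nu(Y_0)<\infty$. The supremum is attained if it is nonzero.
\end{Thm}

\begin{proof}
Put $\lambda_0=\lambda(X_0,Y_0)$. If $X_0^{*k}\preceq Y_0^{*m}$, then $k\nu(X_0)\leq m\nu(Y_0)$. So all the ratios are at most $\lambda_0$, and we are done if $\lambda_0=0$. If $\lambda_0=\infty$, then $X_0$ is not in the thick tensor ideal generated by $Y_0$. Some prime then contains $Y_0$ but not $X_0$ \cite{Bal05}, and it gives the ratio $\infty$. Assume now that $0<\lambda_0<\infty$.

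For each pair $(X,Y)$ of isomorphism classes, apply Proposition \ref{prop:dichotomy} to $\xi_X$ and $\xi_Y$, whose cones are $\sim$-equivalent to $X$ and $Y$. We claim that one can choose $D(X,Y)\in\{D_+,D_-,D_0\}$ for all pairs in such a way that
\begin{equation}\label{eq:choice}
\lambda(X_0,Y_0;M_S)=\lambda_0,\qquad\text{where } M_S=\bigotimes_{(X,Y)\in S}D(X,Y),
\end{equation}
for every finite set $S$ of pairs. For a single $S$ this is possible by Proposition \ref{prop:generic} and induction on $|S|$. A choice that works for $S$ works for all subsets of $S$. The claim therefore follows from the compactness of a product of three-element sets.

Write $X\leq Y$ if $X\preceq_{M_S}Y$ for some $S$. This is a \emph{total} preorder with the properties listed in Lemma \ref{lem:order}. Write $*$ additively. By \eqref{eq:choice},
\begin{equation}\label{eq:slope}
kX_0\leq mY_0\quad\Longrightarrow\quad m/k\geq\lambda_0 .
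\end{equation}
As $\lambda_0<\infty$, we have $X_0\leq cY_0$ for some $c$. If $(m+1)Y_0\leq mY_0$ held for some $m$, then $jY_0\leq mY_0$ for all $j$, and so $kX_0\leq mY_0$ for all $k$. This contradicts \eqref{eq:slope}. Hence $mY_0\leq m'Y_0$ only if $m\leq m'$. Together with totality, this shows that
\[
\nu(X):=\inf\{m/k\mid kX\leq mY_0\}=\sup\{m/k\mid mY_0\leq kX\}.
\]
The first expression is subadditive in $X$ and the second is superadditive, so $\nu$ is additive. It is monotone for a total preorder, so it takes $\oplus$ to $\max$ and $\otimes$ to $\min$. Clearly $\nu(0)=0$, $\nu(\unit)=\infty$ and $\nu(Y_0)=1$. Finally, $\nu(X_0)\geq\lambda_0$ by \eqref{eq:slope}.
\end{proof}

We will compute Berkovich spectra by means of the following converse.

\begin{Prop}\label{prop:dense}
Let $G\subseteq\cM(\cK)$ be closed and stable under scaling. Suppose that for all $X,Y$ the supremum in Theorem \ref{thm:level} is unchanged when $\nu$ is restricted to $G$. Then $G=\cM(\cK)$.
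\end{Prop}

\begin{proof}
Let $\nu\in\cM(\cK)$. If $\nu(X)>\nu(Y)$, then $\lambda(X,Y)>1$, so some $\mu\in G$ has $\mu(X)>\mu(Y)$. For any valuation $\mu$, the two inequalities $\mu(X_i)>\mu(Y_i)$, $i=1,2$, are together equivalent to
\[
\mu\bigl((X_1*Y_2)\otimes(Y_1*X_2)\bigr)>\mu(Y_1*Y_2).
\]
So every finite system of strict inequalities satisfied by $\nu$ is satisfied by some $\mu\in G$. We deduce that $\nu$ lies in the closure of $G$.

Suppose first that $\nu$ takes a value in $(0,\infty)$. After scaling, $\nu(Z)=1$ for some $Z$. A basic neighbourhood of $\nu$ is cut out by finitely many conditions $\mu(X)>m/k$ or $\mu(X)<m/k$. Choose $\mu\in G$ with $\mu(0)<\mu(Z)<\mu(\unit)$ that satisfies the corresponding strict inequalities between $\mu(X^{*k})$ and $\mu(Z^{*m})$. Then $\mu/\mu(Z)$ lies in the neighbourhood.

Otherwise $\nu$ has values in $\{0,\infty\}$. Given finitely many objects, let $X$ be the tensor product of those with value $\infty$, and $Y$ the sum of those with value $0$. For each $N$ some $\mu\in G$ satisfies $\mu(X)>N^2\mu(Y)$. After scaling, $\mu(X)\geq N$ and $\mu(Y)\leq1/N$.
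\end{proof}

\begin{Cor}\label{cor:surj}
A map of $2$-rings $F\colon\cK\to\cL$ induces a surjection $\cM(\cL)\to\cM(\cK)$ if and only if $\lambda(FX,FY)=\lambda(X,Y)$ for all $X,Y\in\cK$.
\end{Cor}

\begin{proof}
Apply Theorem \ref{thm:level} to $\cK$ and $\cL$, and Proposition \ref{prop:dense} to the image of $\cM(\cL)$.
\end{proof}

\section{The generic fibre of a formal spectrum}\label{sec:generic}

We begin with localizations.

\begin{Prop}\label{prop:localization}
Let $\cJ\subseteq\cK$ be a thick tensor ideal and $q\colon\cK\to(\cK/\cJ)^\natural$ the idempotent-completed quotient. Then $q$ identifies $\cM((\cK/\cJ)^\natural)$ with the subspace of valuations that vanish on $\cJ$.
\end{Prop}

\begin{proof}
For every object $W$ of the target we have $W\sim W\oplus\Sigma W$, and the latter is in the image of $q$ \cite{Tho97}. So the map on valuations is injective, and its image consists of valuations that vanish on $\cJ$. Let $\nu$ be such a valuation and suppose $qX\preceq qY$. Then $\xi_Y\otimes X$ factors through some $N\in\cJ$, so $\xi_N\xi_Y$ kills $X$. Hence $\nu(X)\leq\nu(N)+\nu(Y)=\nu(Y)$. It follows that $\nu$ descends to the $\sim$-classes of the target, where it is a valuation.
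\end{proof}

\begin{Def}
For $Z\in\cK$, the \emph{generic fibre} of the formal spectrum along $\supp Z$ is
\[
\Spf(\cK,\supp Z)_\eta=\{\nu\in\cM(\cK)\mid 0<\nu(Z)<\infty\}/\mathbb R_{>0}.
\]
\end{Def}

The condition says that the special point of $\nu$ lies in $\supp Z$ and its generic point does not, so it depends only on $\supp Z$. The generic fibre is homeomorphic to the compact space $\{\nu\mid\nu(Z)=1\}$.

Let $\widehat\cK$ be the $2$-ring of dualizable objects in the completion of $\Ind(\cK)$ along $\supp Z$, and let $F\colon\cK\to\widehat\cK$ be the completion functor. Balmer and Sanders prove that $F$ restricts to an equivalence between the thick tensor ideals generated by $Z$ and by $FZ$ \cite[Theorem 4.6]{BS25}. Heard and Nielsen deduce that $F$ induces an isomorphism of formal spectra \cite[Section 5]{HN26}. The same is true of generic fibres.

\begin{Thm}\label{thm:completion}
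Completion induces a homeomorphism
\[
\Spf(\widehat\cK,\supp FZ)_\eta\xrightarrow{\ \sim\ }\Spf(\cK,\supp Z)_\eta .
\]
\end{Thm}

\begin{proof}
Identify the two ideals by means of $F$ and call the result $\cJ$. The operations $\oplus$, $\otimes$, $*$ and the relation $\preceq$ on $\cJ$ are the same in $\cK$ and in $\widehat\cK$. By compactness it suffices to show that each $\nu\in\cM(\cK)$ with $\nu(Z)=1$ has exactly one extension to $\widehat\cK$.

For $X\in\widehat\cK$ put $X_k=X\otimes Z^{*k}\in\cJ$. An extension $\widehat\nu$ must satisfy $\nu(X_k)=\min(\widehat\nu(X),k)$, so it must be given by $\widehat\nu(X)=\sup_k\nu(X_k)$. Take this as a definition. Then $\widehat\nu\circ F=\nu$. Since $X_k\sim(X_l)_k$ for $l\geq k$, we do have $\nu(X_k)=\min(\widehat\nu(X),k)$.

Let $\circ$ be one of the three operations. As $X\sim_{Z^{*k}}X_k$, Lemma \ref{lem:order} gives $(X\circ Y)_k\sim(X_k\circ Y_k)_k$. Thus
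\[
\min(\widehat\nu(X\circ Y),k)=\min(\nu(X_k\circ Y_k),k).
\]
Letting $k\to\infty$ proves \eqref{eq:axioms} for $\widehat\nu$.
\end{proof}

When $Z$ is understood we write $\Spf(\widehat\cK)_\eta$ for this space.

\section{Even ring spectra}\label{sec:even}

\begin{Not}
For a commutative ring $R$, let $\cM(R)$ be the compact Hausdorff space of functions $x\colon R\to[0,\infty]$ with $x(0)=\infty$, $x(1)=0$, $x(ab)=x(a)+x(b)$ and $x(a+b)\geq\min(x(a),x(b))$. For a finitely generated ideal $I$, let $x(I)$ be the minimum of $x$ on $I$. Every $x$ is induced by a map $R\to\cO_C$, where $C$ is an algebraically closed field with a real valuation $\val$. We use the standard \emph{amalgamation} property: two real-valued extensions of a valued field embed isometrically over it into a third.
\end{Not}

\begin{Def}
A ring is \emph{admissible} if it is a polynomial ring, in at most countably many variables, over a regular domain of finite type over $\bbZ_{(p)}$. A commutative ring spectrum $E$ is \emph{admissible} if $\pi_*E=R[u^{\pm1}]$ with $|u|=2$ and $R=\pi_0E$ admissible.
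\end{Def}

Fix such an $E$ for this section. Our aim is to prove that $\cM(\Perf(E))\cong\cM(R)$.

A polynomial algebra $P=E[T_1,\dots,T_m]=E\otimes\Sigma^\infty_+\mathbb N^m$ is again admissible. For $f\in\pi_0P$ and a $P$-module $M$, write $M/f$ for the cone of $f$ on $M$. Each $f$ is an ideal in $\Perf(P)$. Indeed, if $f\neq0$ then $\pi_1(P/f)=0$, so an endomorphism of $P/f$ is determined by its restriction to $P$. In particular $(P/f)*(P/f')\sim P/ff'$.

\begin{Def}\label{def:exponent}
Let $A$ be a finitely presented $R$-algebra. Choose a presentation $A=\pi_0P/(g_1,\dots,g_r)$ with $P=E[T_1,\dots,T_m]$, and form the Koszul object
\[
Q=P/g_1\otimes_P\dots\otimes_PP/g_r .
\]
It is killed by every element of $(g_1,\dots,g_r)$. Let $X,Y\in\Perf(E)$, and regard them as objects of $\Perf(P)$ by base change. Put $\lambda_A(X,Y)=\lambda(X,Y;Q)$, computed in $P$-modules. Call $f\in A$ an \emph{exponent} of $X$ over $A$ if $X\sim_QP/\tilde f$ for a lift $\tilde f\in\pi_0P$.
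\end{Def}

\begin{Lem}\label{lem:functorial}
These notions do not depend on the presentation or on the lift. If $A\to A'$ is a map of finitely presented $R$-algebras, then $\lambda_{A'}(X,Y)\leq\lambda_A(X,Y)$, and exponents over $A$ map to exponents over $A'$.
\end{Lem}

\begin{proof}
We prove the second sentence for arbitrary presentations $(P,Q)$ and $(P',Q')$ and arbitrary lifts. The first is the case $A=A'$.

Let $t_i\in\pi_0P'$ lift the image of $T_i$ in $A'$. Put $P''=P'\otimes_EP$, and let $Q''$ be the Koszul object over $P''$ on the relations of $A'$ and the elements $T_i-t_i$. Then $Q'\simeq Q''$ as $P'$-modules, and $Q''$ is killed by the kernel of $\pi_0P''\to A'$. This kernel contains the $g_i$, so $Q''$ is a retract of $Q\otimes_PQ''$. Therefore every relation $\preceq_Q$ in $\Perf(P)$ gives a relation $\preceq_{Q''}$ in $\Perf(P'')$.

If $\tilde f\in\pi_0P$ and $\tilde f'\in\pi_0P'$ have the same image in $A'$, they induce homotopic endomorphisms of $Q''$. So $\tilde f$ may be replaced by $\tilde f'$ in these relations. Restricting scalars to $P'$ proves both assertions.
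\end{proof}

Call a finitely presented $R$-algebra $B$ a \emph{chart} if it is admissible and has a presentation by a regular sequence. For such a presentation $\pi_*Q=B[u^{\pm1}]$.

\begin{Lem}\label{lem:rules}
Let $f$ and $f'$ be exponents of $X$ and $Y$ over $A$.
\begin{enumerate}
\item[(a)] The product $ff'$ is an exponent of $X*Y$.
\item[(b)] If $f\mid f'$, then $X\preceq_QY$, and $f$ and $f'$ are exponents of $X\otimes Y$ and $X\oplus Y$ respectively.
\item[(c)] If $A$ is a chart, presented by a regular sequence, and $X\preceq_QY$, then $f\mid f'$.
\end{enumerate}
In particular, over a chart $A$, exponents are unique up to units and
\[
\lambda_A(X,Y)=\inf\{m/k\mid f^k\text{ divides }f'^m\}.
\]
\end{Lem}

\begin{proof}
If $f\mid f'$, then $\tilde f'$ kills $Q/\tilde f$. Parts (a) and (b) now follow from Lemma \ref{lem:order}. In (c), the element $\tilde f'$ kills $Q/\tilde f$, and $\pi_0(Q/\tilde f)=A/f$.
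\end{proof}

We say that a valuation ring is \emph{closed} if its fraction field is algebraically closed. Its rank is arbitrary.

\begin{Lem}\label{lem:alteration}
Let $A$ be a finitely presented $R$-algebra. Every map from $A$ to a closed valuation ring $V$ factors through a chart.
\end{Lem}

\begin{proof}
Write $R$ as a polynomial ring over a regular domain $R_0$ of finite type over $\bbZ_{(p)}$, chosen so large that $A=A_0\otimes_{R_0}R$ with $A_0$ of finite type over $R_0$. The image $A_1$ of $A_0$ in $V$ is a domain of finite type over $\bbZ_{(p)}$. By de Jong \cite[Theorems 4.1 and 8.2]{dJ96}, there is a proper, surjective, generically finite map $W\to\Spec A_1$ with $W$ regular and integral. The function field of $W$ embeds over $A_1$ in the fraction field of $V$, so by properness $\Spec V\to\Spec A_1$ lifts to $W$. Thus $A_0\to V$ factors through a regular domain $B_0=R_0[T_1,\dots,T_m]/\mathfrak a$.

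As both rings are regular, $\mathfrak a$ is locally generated by a regular sequence. So there is $h\in R_0[T_1,\dots,T_m]$, mapping to a unit of $V$, such that $\mathfrak a[1/h]$ is generated by a regular sequence $g_1,\dots,g_r$ of polynomials. Then $B_0[1/h]$ is presented by the regular sequence $hT_0-1,g_1,\dots,g_r$, and $B_0[1/h]\otimes_{R_0}R$ is the required chart.
\end{proof}

\begin{Prop}\label{prop:realize}
Let $V$ be a countable closed valuation ring with a map $R\to V$.
\begin{enumerate}
\item[(a)] The $R$-algebra $V$ is the colimit of a sequence of charts $B_i$. There are a polynomial $E$-algebra $P$ on countably many variables and an associative $P$-algebra $\bbV$ such that $\pi_*\bbV=V[u^{\pm1}]$ is a quotient of $\pi_*P$.
\item[(b)] For $X\in\Perf(E)$, the module $X\otimes_E\bbV$ is a finite sum of shifts of $\bbV$ and of modules $\bbV/t$ with $0\ne t\in V$. In particular, the annihilator of $\pi_*(X\otimes_E\bbV)$ is a principal ideal $(e)$ of $V$.
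\item[(c)] For a lift $\tilde e\in\pi_0P$ we have $X\sim_\bbV P/\tilde e$, and the image of $\tilde e$ in $B_i$ is an exponent of $X$ for all large $i$.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) Start with $B_0=R$. Given $B_i\to V$, either adjoin a variable mapping to a prescribed element of $V$, or divide by a prescribed element of the kernel. Then apply Lemma \ref{lem:alteration} over the admissible ring $B_i$ to obtain $B_{i+1}$. All rings involved are countable, so these steps can be ordered to make the colimit $V$.

We obtain presentations $B_i=\pi_0P_i/(g_1,\dots,g_{r_i})$ by initial segments of one regular sequence. The quotient of an even commutative ring spectrum by a non-zero-divisor is an associative algebra over it \cite{Ang08}; see also \cite[Theorem 1]{HW18}. Choose such a structure for each $g_j$ at the stage where it first appears. The Koszul objects $Q_i$ become a sequence of algebras. Let $P$ and $\bbV$ be the colimits of the $P_i$ and the $Q_i$.

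(b) A valuation ring is coherent, so the homotopy groups of a perfect $\bbV$-module are finitely presented over $V$. They are therefore finite sums of cyclic modules $V$ and $V/t$. Each summand is realized by a map from a shift of $\bbV$ or $\bbV/t$, and the sum of these maps is an equivalence.

(c) The element $\tilde e$ kills each summand in (b). If $e$ is a unit, then $\bbV/e=0$. If $e=0$, a shift of $\bbV$ is one of the summands. Otherwise a shift of $\bbV/e$ is one of them. In all cases $\xi_X$ kills $\bbV/e$, so $X\sim_\bbV P/\tilde e$. By Lemma \ref{lem:kill}(d), this relation amounts to the vanishing of two maps from perfect $P_i$-modules into modules of the form $N\otimes_{P_i}\bbV$, for $i$ large. By compactness they vanish in $N\otimes_{P_i}Q_j$ for large $j$. A second application of Lemma \ref{lem:kill}(d) gives $X\sim_{Q_j}P_j/\tilde e$.
\end{proof}

A map from $R$ to any closed valuation ring factors through a countable closed one: intersect with the algebraic closure of the fraction field of the image. So for each $X$ it factors through a chart over which $X$ has an exponent.

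\begin{Def}
Let $x\in\cM(R)$ be induced by $R\to\cO_C$, with $C$ algebraically closed. For $X\in\Perf(E)$, choose a factorization $R\to A\to\cO_C$ such that $X$ has an exponent $f$ over $A$, and set $\nu_x(X)=\val(f)$.
\end{Def}

Given two factorizations $A$ and $A'$, the map $A\otimes_RA'\to\cO_C$ factors through a chart, over which the two exponents differ by a unit. So $\nu_x(X)$ does not depend on $A$. By amalgamation it does not depend on $C$. Enlarging $A$, we can make the exponents of two given objects comparable for divisibility, so $\nu_x$ is a valuation by Lemma \ref{lem:rules}. It satisfies $\nu_x(E/c)=x(c)$ for $c\in R$. In the notation of Proposition \ref{prop:realize}, with $V\subseteq\cO_C$, we have $\nu_x(X)=\val(e)$.

\begin{Thm}\label{thm:even}
The map $x\mapsto\nu_x$ is a homeomorphism $\cM(R)\to\cM(\Perf(E))$, natural in the admissible ring spectrum $E$. For $X,Y\in\Perf(E)$, the number $\lambda(X,Y)$ is rational or infinite. If it is neither $0$ nor $\infty$, it equals $\nu_x(X)/\nu_x(Y)$ for a point $x$ induced by a map to a discrete valuation ring.
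\end{Thm}

\begin{proof}
\emph{Step 1: continuity.} Fix $X$, and list as $A_1,A_2,\dots$ the finitely presented $R$-algebras over which $X$ has an exponent, say $f_i\in A_i$. We claim that for some $n$, every map from $R$ to a closed valuation ring extends to one of $A_1,\dots,A_n$. If not, choose a counterexample $R\to V_n$ for each $n$. A nonprincipal ultraproduct of the $V_n$ is a closed valuation ring, so it receives an $R$-algebra map from some $A_i$. As $A_i$ is finitely presented, so do infinitely many $V_n$, a contradiction.

Hence $\coprod_{i\leq n}\cM(A_i)\to\cM(R)$ is a surjection of compact Hausdorff spaces, and so a quotient map. The function $x\mapsto\nu_x(X)$ pulls back to the continuous functions $z\mapsto z(f_i)$, so it is continuous.

\emph{Step 2: reduction to a chart.} Fix $X$ and $Y$, write $\lambda_A=\lambda_A(X,Y)$, and assume that $\lambda_R=\lambda(X,Y)>0$. We claim that for every finitely presented $A$:
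\begin{enumerate}
\item[(i)] $\lambda_A=\max(\lambda_{A[T]/(aT-b)},\lambda_{A[T]/(bT-a)})$ for all $a,b\in A$;
\item[(ii)] $\lambda_A=\max(\lambda_{A/a},\lambda_{A/b})$ whenever $ab=0$;
\item[(iii)] $\lambda_A=\lambda_{A[T]/\Phi}$ for every monic polynomial $\Phi$ of positive degree.
\end{enumerate}
In each case $\geq$ holds by Lemma \ref{lem:functorial}. For $\leq$, fix a presentation $(P,Q)$ of $A$ and lift the data to $\pi_0P$. Restriction of scalars to $P$ does not increase $\lambda$. So by Proposition \ref{prop:generic} it suffices to show that $Q$ lies in the thick subcategory of $P$-modules generated by the relevant Koszul objects.

For (i), apply Proposition \ref{prop:dichotomy} to $a,b\colon P\to P$. By construction
\[
D_+\simeq P[T]/(aT-b),\qquad D_-\simeq P[T]/(bT-a),\qquad D_0\simeq P[T^{\pm1}]/(aT-b).
\]
After tensoring with $Q$, the first two are Koszul objects for the algebras in (i). The third is a Koszul object for $A[T,S]/(TS-1,aT-b)$, whose $\lambda$ is at most $\lambda_{A[T]/(aT-b)}$ by Lemma \ref{lem:functorial}. For (ii), $Q$ is a retract of $Q/ab$, which is an extension of $Q/a$ and $Q/b$. For (iii), $P[T]/\Phi$ is a nonzero free $P$-module. This proves the claim.

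Using (i)--(iii) countably many times, we construct a sequence $R=A_0\to A_1\to\cdots$ with $\lambda_{A_j}=\lambda_R$ for all $j$, whose colimit $V$ has the following properties. Of any two elements one divides the other, there are no zero-divisors, and every monic polynomial of positive degree has a root. Also $V\neq0$, because the zero ring has $\lambda=0$. So $V$ is a countable closed valuation ring.

By Proposition \ref{prop:realize}, the map $R\to V$ factors through a chart $B$ over which $X$ and $Y$ have exponents $f$ and $f'$. The map $B\to V$ factors through some $A_j$. Hence $\lambda_R\geq\lambda_B\geq\lambda_{A_j}=\lambda_R$.

\emph{Step 3: conclusion.} By Lemma \ref{lem:rules},
\[
\lambda(X,Y)=\inf\{m/k\mid f^k\text{ divides }f'^m\text{ in }B\}.
\]
As this is positive, $f'\neq0$ and $f$ is not a unit. If $f=0$, then $\lambda(X,Y)=\infty$, and the trivial valuation on $B$ gives a point $x$ with $\nu_x(X)=\infty$ and $\nu_x(Y)=0$. Otherwise, since $B$ is a Krull domain,
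\[
\lambda(X,Y)=\max_{\mathfrak p}\ \ord_{\mathfrak p}(f)/\ord_{\mathfrak p}(f'),
\]
where $\mathfrak p$ runs over the finitely many height one primes containing $f$. This ratio is $\nu_x(X)/\nu_x(Y)$ for $x=\ord_{\mathfrak p}|_R$, which proves the assertions about $\lambda$.

By Step 1, the set of all $\nu_x$ is closed. It is stable under scaling, so it is all of $\cM(\Perf(E))$ by Proposition \ref{prop:dense}. The formula $x(c)=\nu_x(E/c)$ gives injectivity and naturality.
\end{proof}

\section{Chromatic homotopy}\label{sec:chromatic}

From now on all spectra are $p$-local, $\bbS$ is the sphere, and unadorned tensor products are taken over $\bbS$.

\begin{Not}
Let $E$ be periodic complex bordism. It is an admissible commutative ring spectrum, with $MU$ as a retract, and $L=\pi_0E$ is the $p$-local Lazard ring. The ring spectrum $E\otimes E$ is admissible as well. The ring
\[
\Gamma=\pi_0(E\otimes E)=L[b_0^{\pm1},b_1,b_2,\dots]
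\]
classifies isomorphisms of formal group laws, with source and target maps $\eta_L,\eta_R\colon L\to\Gamma$. An ideal $I\subseteq L$ is \emph{invariant} if $\eta_L(I)\Gamma=\eta_R(I)\Gamma$. Let $v_n\in L$ be the coefficient of $t^{p^n}$ in the $p$-series.

For $x,y\in\cM(L)$, write $x\approx y$ if some $z\in\cM(\Gamma)$ restricts to $x$ along $\eta_L$ and to $y$ along $\eta_R$. By amalgamation this is an equivalence relation. Formal groups over local rings admit coordinates, so $\cM(L)/{\approx}$ is the space $\cM^{\mathrm{an}}_{\mathrm{fg}}$ of the introduction. For a finite spectrum $X$ we write $\nu_x(X)=\nu_x(E\otimes X)$.
\end{Not}

\begin{Lem}\label{lem:invariant}
We have $x\approx y$ if and only if $x(I)=y(I)$ for all finitely generated invariant ideals $I$.
\end{Lem}

\begin{proof}
If $z$ restricts to $x$ and $y$, then $x(I)=z(\eta_L(I)\Gamma)=y(I)$. For the converse, given $c\in L$, write $\eta_R(c)=\sum_\alpha\eta_L(c_\alpha)b^\alpha$. The $c_\alpha$ span a subcomodule by coassociativity, so they generate an invariant ideal $I_c$, which contains $c$. Extend $x$ along $\eta_L$ to the Gauss valuation on $\Gamma$, and restrict along $\eta_R$. This gives a point $\widehat x\approx x$ with $\widehat x(c)=x(I_c)$. The hypothesis implies $\widehat x=\widehat y$.
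\end{proof}

\begin{Lem}\label{lem:heights}
Let the formal group of $x\in\cM(L)$ have special fibre of height $h$ and generic fibre of height $h'$. For a finite spectrum $X$, we have $\nu_x(X)>0$ if and only if $K(h)_*X\neq0$, and $\nu_x(X)=\infty$ if and only if $K(h')_*X\neq0$.
\end{Lem}

\begin{proof}
The two conditions say that an exponent of $E\otimes X$ vanishes in the residue field, respectively the fraction field, of $\cO_C$. So we may assume that $x$ is a trivial valuation, and take $V$ in Proposition \ref{prop:realize} to be a field. Then $\bbV$ is a sum of shifts of one Morava $K$-theory \cite[Proposition 1.8]{HS98}. Its index is the height of the formal group, because the ideals $(p,v_1,\dots,v_j)$ are invariant. The claim follows from Proposition \ref{prop:realize}(b) and (c).
\end{proof}

We use the nilpotence theorem in the following form, due to Hopkins and Smith; see \cite[Theorem 3.30]{Mat17} for a proof. Let $N\to\bbS$ be the fibre of the unit of $MU$.

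\begin{Thm}[Hopkins--Smith]\label{thm:curve}
There is a function $\phi(d)=o(d)$ with the following property. If $W$ is a connective spectrum, $i<d$ and $s\geq\phi(d)$, then $\pi_i(N^{\otimes s}\otimes W)\to\pi_iW$ is zero.
\end{Thm}

\begin{Prop}\label{prop:descent}
Let $a\colon A\to\bbS$ be a map of finite spectra that kills $X\otimes MU$, where $X$ is finite, and let $\epsilon>0$. Then $a^{j+\lceil\epsilon j\rceil}$ factors through $\xi_X^j$ for all large $j$. Consequently $\lambda(X,Y)=\lambda(E\otimes X,E\otimes Y)$ for all finite spectra $X$ and $Y$.
\end{Prop}

\begin{proof}
Put $s=\lceil\epsilon j\rceil$. The cone $M$ of $N^{\otimes s}\to\bbS$ has a filtration with $s$ layers, each a tensor multiple of $MU$. By Lemma \ref{lem:filtration}, the map $a^{j+s}$ kills $X^{*j}\otimes M$. So the composite
\[
\alpha\colon A^{\otimes(j+s)}\to\bbS\to X^{*j}
\]
lifts to $N^{\otimes s}\otimes X^{*j}$. Regard $\alpha$ as a class in $\pi_0$ of $(A^\vee)^{\otimes(j+s)}\otimes X^{*j}$. This spectrum is $(-c(j+s))$-connective, for an integer $c$ that depends only on $A$ and $X$. For large $j$ we have $s\geq\phi(c(j+s)+1)$, and then $\alpha=0$ by Theorem \ref{thm:curve}. This is the first claim.

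If $(E\otimes X)^{*k}\preceq(E\otimes Y)^{*m}$ in $\Perf(E)$, then $\xi_Y^m$ kills $X^{*k}\otimes MU$. The first claim, applied to $\xi_Y^m$ and $X^{*k}$, gives $\lambda(X,Y)\leq(1+\epsilon)m/k$. So $\lambda(X,Y)\leq\lambda(E\otimes X,E\otimes Y)$. The opposite inequality holds for any map of $2$-rings.
\end{proof}

\begin{Thm}\label{thm:sphere}
The map $x\mapsto\nu_x$ induces a homeomorphism
\[
\cM(L)/{\approx}\ \xrightarrow{\ \sim\ }\cM(\Sp^c_{(p)}).
\]
For finite spectra $X$ and $Y$, the number $\lambda(X,Y)$ is rational or infinite. If it is neither $0$ nor $\infty$, it is attained at a formal group over a discrete valuation ring.
\end{Thm}

\begin{proof}
By Theorem \ref{thm:even}, Proposition \ref{prop:descent} and Corollary \ref{cor:surj}, the map $\cM(L)\to\cM(\Sp^c_{(p)})$ is continuous and surjective, and the assertions about $\lambda$ hold. If $z\in\cM(\Gamma)$ restricts to $x$ and $y$, then by naturality
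\[
\nu_x(X)=\nu_z(E\otimes E\otimes X)=\nu_y(X).
\]
It remains to show that if $\nu_x$ and $\nu_y$ restrict to the same valuation $\nu$ on finite spectra, then $x\approx y$. Let $I=(c_1,\dots,c_r)$ be an invariant ideal. By Lemma \ref{lem:invariant} and symmetry, it is enough to prove that $y(I)\leq x(I)$. We may assume $x(I)<\infty$.

Suppose first that $\nu$ has values in $\{0,\infty\}$. Finite spectra of every type exist \cite{Mit85}. So by Lemma \ref{lem:heights}, the special and generic fibres of $x$ and of $y$ all have the same height. By Lazard's classification, the vanishing of $I$ at a geometric point depends only on the height. Since $x(I)<\infty$, the ideal $I$ does not vanish at this height, and $y(I)=0$.

Now suppose that $\nu$ takes a value in $(0,\infty)$. Taking a $*$-power, we find a finite spectrum $Z$ with $x(I)<\nu(Z)<\infty$. We construct a map of finite spectra that approximates $I$.

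Let $Q=E/c_1\otimes_E\dots\otimes_EE/c_r$. The $E\otimes E$-module $E\otimes Q$ is killed by $\eta_R(I)$, and hence by $\eta_L(I)$. In particular, the unit class in $E_0Q$ is annihilated by $I$. Writing the spectrum $Q$ as a filtered colimit of finite spectra, we factor its unit as $\bbS\to W_0\to Q$, with $W_0$ finite and the unit class in $E_0W_0$ annihilated by $I$. Put $W=W_0\otimes Z\otimes Z^\vee$, and let $a\colon A\to\bbS$ be the fibre of the unit $\bbS\to W$. We claim that there is a constant $\kappa<\infty$ such that, for all $k\geq1$,
\begin{equation}\label{eq:sandwich}
k\cdot\min(y(I),\nu(Z))\ \leq\ \nu(\cone(a^k))\ \leq\ k\cdot x(I)+\kappa .
\end{equation}
Since $x(I)<\nu(Z)$, this implies $y(I)\leq x(I)$.

For the upper bound, let $V$, $P$ and $\bbV$ be as in Proposition \ref{prop:realize} for the point $x$. Since $\nu(W)\leq\nu(Z)<\infty$, the module $\pi_*(W\otimes\bbV)$ is torsion. So $A\otimes\bbV\simeq(P\oplus D)\otimes_P\bbV$, where $D$ is a finite sum of shifts of modules $P/\tilde t_i$ and each $\tilde t_i$ has nonzero image $t_i\in V$. By induction,
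\[
A^{\otimes k}\otimes\bbV\simeq(P\oplus D)^{\otimes_Pk}\otimes_P\bbV
\]
as $P$-modules. Its homotopy is therefore the sum of $V[u^{\pm1}]$ and a module annihilated by $t=\prod t_i$.

Choose $c\in I$ with $x(c)=x(I)$. By the choice of $W_0$, the element $c$ lies in the image of $E_0A\to L$. Hence the nonzero element $c^k\in V$ lies in the image of
\[
a^k\colon\pi_*(A^{\otimes k}\otimes\bbV)\to V[u^{\pm1}].
\]
So the cokernel of this map is annihilated by $c^k$, and its kernel is the torsion submodule, which is annihilated by $t$. Thus $c^kt$ annihilates $\pi_*(\cone(a^k)\otimes\bbV)$. This gives the upper bound with $\kappa=\val(t)$.

For the lower bound, let $V'$ and $\bbV'$ be as in Proposition \ref{prop:realize} for the point $y$. Let $\varpi\in V'$ generate the sum of $IV'$ and the annihilator of $\pi_*(Z\otimes\bbV')$, so that $\val(\varpi)=\min(y(I),\nu(Z))$. The $E$-module $M=\bbV'/\varpi$ is killed by $I$, and by $\xi_Z$ in view of Proposition \ref{prop:realize}(c). Each map of spectra in the composite
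\[
M\to M\otimes E\to M\otimes Q\to M\otimes Q\otimes Z\otimes Z^\vee
\]
is split injective. The first splits because $M$ is an $E$-module. The second splits because the $E\otimes E$-module $M\otimes E$ is killed by $\eta_L(I)$, and hence by $\eta_R(I)$. The third splits because $\xi_Z$ kills $M$.

The composite factors through $M\to M\otimes W$, so $a$ kills the spectrum $M$. Therefore $a^k$ kills $\bbV'/\varpi^k$, and the $V'$-linear map
\[
V'/\varpi^k\to\pi_0(\cone(a^k)\otimes\bbV'/\varpi^k)
\]
is injective. The image of $1$ comes from $\pi_0(\cone(a^k)\otimes\bbV')$, so the annihilator of the latter module is contained in $(\varpi^k)$. This proves \eqref{eq:sandwich}.
\end{proof}

Now fix $n\geq1$, and let $F(m)$ denote a finite spectrum of type $m$.

\begin{Thm}\label{thm:telescope}
The maps
\[
\cM((L_n\Sp)^c)\to\cM((L_n^f\Sp)^c)\to\cM(\Sp^c_{(p)})
\]
identify each of the first two spaces with the subspace of formal groups whose special fibre has height at most $n$. In particular, $L_n\colon(L_n^f\Sp)^c\to(L_n\Sp)^c$ preserves asymptotic levels.
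\end{Thm}

\begin{proof}
The $2$-ring $(L_n^f\Sp)^c$ is the idempotent-completed quotient of $\Sp^c_{(p)}$ by the ideal generated by $F(n+1)$. So its Berkovich spectrum is as stated, by Proposition \ref{prop:localization} and Lemma \ref{lem:heights}.

Put $E'=E[v_n^{-1}]$. This ring spectrum is admissible and Landweber exact of height $n$. It is therefore $E(n)$-local, and by the Hopkins--Ravenel theorem $L_n\bbS$ lies in the thick tensor ideal that it generates; see \cite[Chapter 8]{Rav92} and \cite[Theorem 5.3]{HSa99}. For $X,Y\in(L_n\Sp)^c$, Proposition \ref{prop:generic} gives
\[
\lambda(X,Y)\leq\lambda(X,Y;E')\leq\lambda(E'\otimes X,E'\otimes Y)\leq\lambda(X,Y).
\]
By Theorem \ref{thm:even} and Corollary \ref{cor:surj}, the map $\cM(L[v_n^{-1}])\to\cM((L_n\Sp)^c)$ is surjective.

Suppose that two points of $\cM(L[v_n^{-1}])$ give the same valuation on finite spectra. By Theorem \ref{thm:sphere} they are the restrictions of a point of $\cM(\Gamma)$. That point extends to the admissible ring $\pi_0(E'\otimes E')$, so the two valuations agree on $(L_n\Sp)^c$. Thus $\cM((L_n\Sp)^c)$ embeds in $\cM(L)/{\approx}$, as the set of classes containing a point $x$ with $x(v_n)=0$.

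Such a point has special fibre of height at most $n$. Conversely, in every height $h\leq n$ there is a formal group law with $v_n\neq0$, so the invariant ideal $I_{v_n}$ vanishes only in heights greater than $n$. If the special fibre of $x$ has height at most $n$, then $\widehat x(v_n)=x(I_{v_n})=0$, in the notation of the proof of Lemma \ref{lem:invariant}. The last assertion of the theorem follows from Corollary \ref{cor:surj}.
\end{proof}

Recall that $\cX_n=\{x\in\cM(\pi_0E_n)\mid x(\mathfrak m)=1\}$.

\begin{Thm}\label{thm:LT}
There are homeomorphisms
\[
\cX_n/\bbG_n\xrightarrow{\ \sim\ }\Spf(\Sp_{K(n)}^\dual)_\eta\xrightarrow{\ \sim\ }\Spf(\Sp_{T(n)}^\dual)_\eta ,
\]
the second of which is induced by $K(n)$-localization.
\end{Thm}

\begin{proof}
The categories $\Sp_{K(n)}$ and $\Sp_{T(n)}$ are the completions of $L_n\Sp$ and $L_n^f\Sp$ along the support of $F(n)$. By Theorems \ref{thm:completion} and \ref{thm:telescope}, the second map is a homeomorphism. By Lemma \ref{lem:heights}, both spaces consist of the classes of pairs $(C,F)$, up to scaling, whose special fibre has height $n$ and whose generic fibre has height less than $n$. We may take $C$ complete and algebraically closed. We fix the scaling by requiring that the invariant ideal $I_n=(p,v_1,\dots,v_{n-1})$ have valuation $1$.

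By Lubin--Tate theory, $\Spf\pi_0E_n$ is a pro-\'etale $\bbG_n$-torsor over the formal neighbourhood of the height $n$ point in the moduli stack of formal groups \cite[Section 7]{Goe08}. The ring $\cO_C$ is $I_n$-adically complete and strictly henselian. So isomorphism classes of such formal groups over $\cO_C$ correspond to $\bbG_n$-orbits of maps $\pi_0E_n\to\cO_C$ under which $\mathfrak m$ has valuation $1$.

It follows that restriction along $L\to\pi_0E_n$ defines a continuous surjection from $\cX_n/\bbG_n$ to the generic fibre. If two points of $\cX_n$ have the same image, then by Theorem \ref{thm:sphere} and amalgamation they are induced by maps to a single $\cO_C$ that classify isomorphic formal groups. So they lie in the same orbit. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.
\end{proof}

\section{Further examples}\label{sec:examples}

We first check that for ordinary rings the construction gives the expected space.

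\begin{Prop}\label{prop:rings}
For every commutative ring $R$, the rule $x(c)=\nu(\cone(c))$ defines a homeomorphism $\cM(\Perf(R))\cong\cM(R)$. For a finitely generated ideal $I$, the generic fibre of $\Spf(\Perf(R),V(I))$ is $\{x\in\cM(R)\mid x(I)=1\}$.
\end{Prop}

\begin{proof}
Both sides take filtered colimits of rings to limits, so we may assume that $R$ is finitely generated. Every $c\in R$ kills its Koszul complex $\cone(c)$. We follow Section \ref{sec:even}, with Definition \ref{def:exponent} changed as follows. For a finitely generated $R$-algebra $A$, compute $\lambda_A$ in $\Perf(A)$, and call $f$ an exponent of $X$ if $A\otimes_RX\sim\cone(f)$ in $\Perf(A)$.

Lemma \ref{lem:functorial} is now immediate, and Lemma \ref{lem:rules}(a)--(c) hold over every $A$. A perfect complex over a valuation ring $V$ is a sum of shifts of $V$ and of complexes $\cone(t)$. Such a decomposition is defined over a finitely generated $R$-subalgebra of $V$, which we may take to be normal. These normal domains replace the charts.

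The proof of Theorem \ref{thm:even} then applies with one change. In (i) and (ii) of Step 2, the cones that occur are no longer the quotient rings themselves. Each has at most two homology groups, which are modules over the corresponding quotient ring, so Proposition \ref{prop:generic} gives the same bounds. For the last assertion, take $Z$ to be a Koszul complex on generators of $I$.
\end{proof}

For example, if $R$ is flat and topologically of finite type over $\bbZ_p$ and $I=(p)$, the generic fibre is the Berkovich spectrum of the affinoid algebra $R[1/p]$.

\begin{Exa}
Let $p=2$. The $E$-modules $E\otimes\mathbb{RP}^2$ and $E\otimes\mathbb{RP}^4$ are shifts of the cones of
\[
2\qquad\text{and}\qquad\begin{pmatrix}2&v_1\\0&2\end{pmatrix}.
\]
Computing elementary divisors, we find for $x(2)<\infty$ that
\[
\nu_x(\mathbb{RP}^2)=x(2),\qquad\nu_x(\mathbb{RP}^4)=2x(2)-\min(x(2),x(v_1)).
\]
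These two spectra have the same Balmer support. Together their valuations measure the valuation of the Hasse invariant, truncated at that of $2$, which varies continuously on $\cX_n$ for $n\geq2$. Theorem \ref{thm:level} gives $\lambda(\mathbb{RP}^4,\mathbb{RP}^2)=2$ and $\lambda(\mathbb{RP}^2,\mathbb{RP}^4)=1$.
\end{Exa}

\begin{Exa}
Let $a\colon A\to\bbS$ be a map of finite spectra whose class in $MU^0(A)$ is divisible by $p^r$. Then $a$ kills $\bbS/p^r\otimes MU$, and $\xi_{\bbS/p^r}$ factors through $p^r$. By Proposition \ref{prop:descent}, the smash power $a^{\otimes k}$ is divisible by $p^{\,rk-o(k)}$. So divisibility in complex cobordism lifts to the sphere at the same asymptotic rate.
\end{Exa}

\end{document}
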